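\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\diag}{\mathrm{diag}}
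\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[Abelian differentials with prescribed periods]{Volumes of linear subvarieties and the number of Abelian differentials with prescribed periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haupt's theorem and its refinements say which vectors are the periods of an Abelian differential in a given stratum. We determine how many such differentials there are, and how they are distributed. Let $g\geq3$, and fix a period vector of positive area whose $a$-periods satisfy an explicit Diophantine condition. We count the differentials with these periods whose period matrix lies in a large box, using the volume in relative periods when there are several zeros. We obtain an asymptotic formula with a power saving, whose constant is the Masur--Veech volume of the stratum divided by $\zeta(2g)$. We also show that these differentials equidistribute in the stratum at a polynomial rate. The results hold for all arithmetic linear subvarieties of rank at least three. For absolutely rigid ones, the constant is an explicit rational multiple of the top self-intersection number of the tautological line bundle.
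\end{abstract}
\maketitle

\section{Statements of the main results}
\subsection{Counting differentials with prescribed periods}
Let $\cH$ be a stratum, or a component of a stratum, of Abelian differentials $(\Sigma,\omega)$ of genus $g$ with $n$ labelled zeros. The Masur--Veech measure $\mu$ lives on the differentials of area one. It gives a set $E$ of such differentials the mass
$$
\mu(E)=2\dim_\C\cH\cdot\mathrm{Leb}\{(\Sigma,t\omega):\ (\Sigma,\omega)\in E,\ 0<t<1\},
$$
where $\mathrm{Leb}$ is the Lebesgue measure in integral period coordinates.

A {\em marking} of $(\Sigma,\omega)$ is a symplectic basis $(a_i,b_i)$ of $H_1(\Sigma,\Z)$. A marked differential $x$ has a period vector $\chi(x)=(w,u)\in\C^g\times\C^g$, where $u_i=\int_{a_i}\omega$ and $w_i=\int_{b_i}\omega$. It also has a period matrix $Z(x)$ in the Siegel half space $\Hb_g$, and $w=Z(x)u$. The area of $\omega$ is $\Im(\bar u^tw)$.

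Fix $\chi=(w,u)$ of area one, and let $\cF_\chi$ be the set of marked differentials in $\cH$ with period vector $\chi$. This is a complex manifold of dimension $n-1$, with the relative periods as local coordinates. Let $\nu$ be the Lebesgue measure in these coordinates. For the minimal stratum $\cH(2g-2)$, it is the counting measure. The period matrices of the points of $\cF_\chi$ lie in
$$
\Hb_\chi:=\{Z\in\Hb_g:\ Zu=w\},
$$
which is a totally geodesic copy of $\Hb_{g-1}$. We normalize its invariant measure $\vol$ so that a fundamental domain of $\Sp(2g-2,\Z)$ in $\Hb_{g-1}$ has volume one. For $\cB\subset\Hb_\chi$ and $E\subset\cH$, set
$$
\cN_\chi(\cB,E):=\nu\{x\in\cF_\chi:\ Z(x)\in\cB,\ x\text{ lies over }E\}.
$$
Fix $R>2|u|^{-2}$. We will count in the boxes
$$
\cB_{S,T}:=\{X+\imath Y\in\Hb_\chi:\ \|X\|\leq S,\ \ T^{-1}I\leq Y\leq RI\},
$$
where $\|\cdot\|$ is the Hilbert--Schmidt norm.

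Call $u$ {\em Diophantine} if the space $D_u:=\{\xi\in\R^g:\ \xi^tu=0\}$ has codimension two, and there are $c_0,A_0>0$ such that
\begin{equation}\label{eq:dioph}
\|q_{|D_u}\|\geq c_0\|q\|^{-A_0}\quad\text{for every non-zero integral quadratic form $q$ on $\R^g$.}
\end{equation}
For $g\geq3$, almost every $u$ is Diophantine by the Borel--Cantelli lemma. If $u$ has algebraic entries, Liouville's inequality gives \eqref{eq:dioph} as soon as $D_u$ lies in no rational quadric. An example in genus three is $u=(-2^{1/7}-\imath 2^{3/7},1,\imath)$.

Throughout, {\em definable} means definable in the o-minimal structure $\R_{\rm an,exp}$. The whole stratum and its semialgebraic subsets are definable. The balls in a relatively compact period chart form a definable family.

\begin{Theorem}\label{th:strata}
Let $g\geq3$, and let $\chi=(w,u)$ be a vector of area one with $u$ Diophantine. There are $A,\delta>0$ such that, for $T$ large and $S\geq T^A$,
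\begin{equation}\label{eq:main}
\cN_\chi(\cB_{S,T},E)=\left(\frac{\mu(E)}{\zeta(2g)}+O(T^{-\delta})\right)\vol(\cB_{S,T})
\end{equation}
for every definable set $E$ of differentials of area one in $\cH$. The implied constant is uniform when $E$ varies in a definable family. Moreover $\vol(\cB_{S,T})\sim c\,S^{(g-1)(g-2)/2}\,T^{g(g-1)/2}$ for some $c>0$.
\end{Theorem}

The set $E$ need not be relatively compact, and the $b$-periods are subject only to the area condition. For example, $\cH(4)$ has volume $61\pi^6/108864$ (see \cite{EO01}). So the number of marked differentials in $\cH(4)$ with periods $\chi$ and period matrix in $\cB_{S,T}$ is asymptotic to $\frac{305}{576}\vol(\cB_{S,T})$. Taking for $E$ a small ball gives an effective form of Haupt's theorem.

\begin{Corollary}\label{cor:haupt}
Let $g$ and $\chi$ be as in Theorem~\ref{th:strata}, and let $K\subset\cH$ be a compact set of differentials of area one. There is $A'>0$ with the following property. For all small $\eps$, every point of $K$ is within distance $\eps$ of a differential in $\cH$ admitting a marking with period vector exactly $\chi$ and with $\|Z\|,\ \|(\Im Z)^{-1}\|\leq\eps^{-A'}$.
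\end{Corollary}

On compact parts of the stratum, and without a rate, one can drop the Diophantine condition and count in round balls.

\begin{Theorem}\label{th:balls}
Let $g\geq3$, and let $\chi$ be a vector of area one whose entries generate a dense subgroup of $\C$. Let $\cB_t\subset\Hb_\chi$ be the Riemannian ball of radius $t$ about any fixed point. For every relatively compact definable set $E$ of differentials of area one,
$$
\lim_{t\to\infty}\frac{\cN_\chi(\cB_t,E)}{\vol(\cB_t)}=\frac{\mu(E)}{\zeta(2g)}.
$$
\end{Theorem}

\subsection{Volumes of linear subvarieties as densities}
Let $\Omega\cM\subset\cH$ be an irreducible {\em arithmetic linear subvariety}. This is an algebraic subvariety whose local branches are given, in period coordinates, by subspaces $V$ defined over $\Q$. We replace it by its normalization. Let $\pp$ be the projection from relative to absolute cohomology. Then $\pp(V)$ is a symplectic Hodge substructure of $H^1(\Sigma,\C)$ (see \cite{Filip}). Its dimension is $2r$, where $r$ is the {\em rank} of $\Omega\cM$.

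Choose a lattice $\Lambda$ in the standard symplectic space $\Q^{2r}$ that is isomorphic to $\pp(V)\cap H^1(\Sigma,\Z)$. A marking is now a symplectic isomorphism between these two lattices. It yields a period vector $\chi\in\C^{2r}$ and a period matrix $Z\in\Hb_r$. Let $\nu$ be the Lebesgue measure on $V\cap\ker\pp$ normalized by the Gaussian integer points. Let $\mathrm{Leb}$ be the product of $\nu$ and the standard measure of $\C^{2r}$. All the definitions above then make sense with $r$ in place of $g$, and points with automorphisms are counted with their orbifold weights. Set
$$
\Gamma_0:=\Sp(2r,\Z),\qquad\Gamma_\Lambda:=\Sp(\Lambda),\qquad i_\Lambda:=\frac{[\Gamma_0:\Gamma_0\cap\Gamma_\Lambda]}{[\Gamma_\Lambda:\Gamma_0\cap\Gamma_\Lambda]}.
$$
Following \cite{Ng}, we call $\Omega\cM$ {\em absolutely rigid} if $V\cap\ker\pp=\{0\}$. We write $\overline\cM$ for the closure of its projectivization in the projectivized Hodge bundle over $\overline{\mathfrak M}_{g,n}$.

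\begin{Theorem}\label{th:linear}
Let $\Omega\cM$ be an arithmetic linear subvariety of rank $r\geq3$.
\begin{itemize}
\item[a)] Theorem~\ref{th:strata} holds for $\Omega\cM$, with $r$ in place of $g$ and $i_\Lambda\zeta(2r)$ in place of $\zeta(2g)$.
\item[b)] Theorem~\ref{th:balls} holds for $\Omega\cM$ with the same changes.
\item[c)] If $\Omega\cM$ is absolutely rigid and $E$ is its whole locus of area one, the constant in a) is
$$
\frac{\mu(E)}{i_\Lambda\zeta(2r)}=\frac{4}{i_\Lambda\,|\zeta(1-2r)|}\,\Big|c_1^{2r-1}(\mathcal O(-1))\cdot[\overline\cM]\Big|\in\Q,
$$
where the intersection number is taken in the orbifold sense.
\end{itemize}
\end{Theorem}

This contains Theorems~\ref{th:strata} and~\ref{th:balls}. Through canonical double covers, it also applies to the strata of finite area quadratic differentials of rank at least three.

\begin{Remark}
The proof of \eqref{eq:main} uses both $r\geq3$ and $S\geq T^A$. We do not prove an asymptotic formula for the whole stratum in round balls. The statements concern all of $\cF_\chi$, and not its connected components one at a time.
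\end{Remark}

\subsection{Context and related works}
Haupt \cite{Haupt} characterized the period vectors of Abelian differentials. Kapovich \cite{Kap} gave a second proof, in which Ratner's theorem is applied to $\Sp(2g-2,\R)\subset\Sp(2g,\R)$. Bainbridge, Johnson, Judge and Park \cite{BJJP} and Le Fils \cite{LF} then solved the realization problem in each stratum; see \cite{Faraco} for a survey. Ergodicity and leaf closures of the isoperiodic foliation were studied by McMullen \cite{McM}, Calsamiglia, Deroin and Francaviglia \cite{CDF}, Hamenst\"adt \cite{Ham}, and Winsor \cite{Win}, among others. These results are qualitative. We know of no earlier asymptotic count of the differentials with given non-discrete periods, and of no rate of equidistribution for them.

Masur--Veech volumes are usually read off from the count of square-tiled surfaces \cite{EO01}, where the periods lie in a lattice and the area grows. Nguyen \cite{Ng} proved that the volume of an absolutely rigid linear subvariety is a self-intersection number. Theorem~\ref{th:linear} shows that the same volume governs the count for a single period vector. Part c) is deduced from Nguyen's formula.

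Several ingredients come from earlier work. The homogeneous model of \textsection\ref{sec:model} is that of \cite{Kap,McM,CDF}. The passage from equidistribution to counting follows Eskin and McMullen \cite{EMc}, and Theorem~\ref{th:balls} is close in spirit to \cite{GW} and \cite{TT}. Fourier analysis on a torus was used to make a case of Ratner's theorem effective by Str\"ombergsson \cite{Str}. The main additional work here is to control the non-compact part of the stratum.

\subsection{Outline of the proof of Theorem~\ref{th:linear} a)}
The count is the integral, over a box in an orbit of $\Sp(2r-2,\R)$, of a function $F$ on an arithmetic quotient of $\Sp(2r,\R)$. The function $F$ is discontinuous and unbounded. In \textsection\ref{sec:tame} we write it as a superposition of indicator functions of definable sets, with polynomial bounds.

For fixed $Y$, the real part $X$ of a point of $\Hb_\chi$ moves in an affine space of dimension $(r-1)(r-2)/2>0$. By \eqref{eq:dioph}, this space equidistributes in the torus of real symmetric matrices modulo integral ones. The torus is a closed horosphere, and for most $Y$ it equidistributes in turn.

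It remains to bound the contribution of the cusps. Discreteness of the lattice alone gives, for each dyadic part of the cusp, a bound as large as the main term. In \textsection\ref{sec:cusp} we gain a power from the fact that the periods of a degenerating differential, in a reduced basis, lie close to a real quadric.

\section{The homogeneous model}\label{sec:model}
From now on $r\geq3$ and $N:=r(r-1)/2$. The letters $C,c,\delta$ denote positive constants that may change from line to line. They may depend on $\Omega\cM$, $\chi$, $R$ and the definable family containing $E$.

\subsection{Invariant measures}
Let $G=\Sp(2r,\R)$. It acts linearly on the vectors $(b,a)\in\C^r\times\C^r$, and by isometries on $\Hb_r$ for the metric $\mathrm{tr}(Y^{-1}dZ\,Y^{-1}d\bar Z)$. We write $d$ for the distance. For $B\in\Sym_r(\R)$, the element $\nn(B)\in G$ is $(b,a)\mapsto(b+Ba,a)$, and it sends $Z$ to $Z+B$. Define
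$$
\cD:=\{(b,a):\ \Im(\bar a^tb)=1\},\qquad\cE:=\{(Z,(b,a))\in\Hb_r\times\cD:\ b=Za\}.
$$
Let $e_1,\dots,e_r$ be the standard basis of $\R^r$, and take $o=(\imath I,(\imath e_r,e_r))$ as base point. Then $\cD=G/H$ with $H=\Sp(2r-2,\R)$, and $\cE=G/\mathrm U(r-1)$. The fiber of $\cE\to\cD$ over $\chi$ is $\Hb_\chi$.

Let $\sigma$ be the measure on $\cD$ for which the Lebesgue measure on the cone $\{t\chi\}$ is $t^{4r-1}dt\,d\sigma$. Let $\mm$ be the $G$-invariant measure on $\cE$ given by $\sigma$ on the base and $\vol$ on the fibers.

\begin{Lemma}\label{lm:zeta}
We have $\mm(\Gamma_0\backslash\cE)=\zeta(2r)$, and hence $\mm(\Gamma_\Lambda\backslash\cE)=i_\Lambda\zeta(2r)$.
\end{Lemma}
\begin{proof}
Give $G$ and $H$ the Haar measures defined by their Lie algebras over $\Z$. Then $\Gamma_0$ has covolume $\prod_{j\leq r}\zeta(2j)$, and $\Sp(2r-2,\Z)$ has covolume $v:=\prod_{j<r}\zeta(2j)$ (see \cite{Lan}). The integral Lie algebra of $G$ maps onto the integral tangent lattice of $\cD$ at the base point. So the quotient measure on $\cD$ is the Lebesgue measure divided by the differential of the area. As the area equals $t^2$, this is $\sigma/2$. Since $-I$ acts trivially on $\Hb_{r-1}$, the Haar measure of $H$ pushes forward to $2v\cdot\vol$. Hence that of $G$ pushes forward to $v\cdot\mm$. Finally, $\Gamma_0$ and $\Gamma_\Lambda$ act freely on almost all of $\cE$.
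\end{proof}

\subsection{The counting function}
Fix a principal congruence subgroup $\Gamma\subset\Gamma_0\cap\Gamma_\Lambda$ of level $L\geq3$. It is torsion free and normal in $\Gamma_0$. Let $\widetilde\cM$ be the space of marked differentials in $\Omega\cM$. We add a level three structure on $\Sigma$ to the data, which multiplies both sides of all our formulas by the same integer. Then $\Gamma\backslash\widetilde\cM$ is a smooth quasi-projective variety, possibly disconnected. Let $\widetilde E\subset\widetilde\cM$ be the preimage of $E$.

Let $0<\eps\leq1$, and let $v_\eps\asymp\eps^{2N}$ be the volume of a ball of radius $\eps$ in $\Hb_\chi$. For $(Z,\chi')\in\cE$ define
$$
F(Z,\chi'):=v_\eps^{-1}\,\nu\{x\in\cF_{\chi'}\cap\widetilde E:\ d(Z(x),Z)\leq\eps\}.
$$
This function is $\Gamma$-invariant. Locally $\mu$ is the product of $\sigma$ and $\nu$. So by Fubini's theorem and Lemma~\ref{lm:zeta}, the mean value of $F$ on $\Gamma\backslash\cE$ is
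\begin{equation}\label{eq:mean}
\langle F\rangle=\frac{\mu(\Gamma\backslash\widetilde E)}{\mm(\Gamma\backslash\cE)}=\frac{\mu(E)}{i_\Lambda\zeta(2r)}.
\end{equation}
Suppose that $\cB^+\subset\Hb_\chi$ contains the $\eps$-neighborhood of $\cB$, and that $\cB$ contains the $\eps$-neighborhood of $\cB^-$. Then
\begin{equation}\label{eq:sandwich}
\int_{\cB^-}F(Z,\chi)\,d\vol\ \leq\ \cN_\chi(\cB,E)\ \leq\ \int_{\cB^+}F(Z,\chi)\,d\vol.
\end{equation}

\subsection{The boxes}
We will use several times the following standard estimate. If $P\neq0$ is a real polynomial of degree at most two, then
\begin{equation}\label{eq:sublevel}
\text{the set $\{|P|\leq\eta\}$ has measure $O\big((\eta/\|P\|)^{1/2}\big)$ in the unit ball.}
\end{equation}
For a quadratic form, the same bound holds on the unit sphere.

Assume that $D_u$ has codimension two. Let $U:=\{B\in\Sym_r(\R):\ Bu=0\}$. It is spanned by the matrices $\xi\xi^t$ with $\xi\in D_u$, and has dimension $(r-1)(r-2)/2$. Put
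$$
\cY:=\{Y:\ \bar u^tYu=1,\ \ T^{-1}I\leq Y\leq RI\},\qquad d\rho:=(\det Y)^{-r}dY,
$$
where $dY$ is the Lebesgue measure on the hyperplane $\bar u^tYu=1$.

Let $\lambda_1\leq\dots\leq\lambda_r$ be the eigenvalues of $Y\in\cY$. Note that $|u|^{-2}\leq\lambda_r\leq R$. A {\em shell} is a non-empty subset of $\cY$ defined by $\ell_i\leq\lambda_i<2\ell_i$, where the $\ell_i$ are powers of two. Its {\em weight} is $W(\ell):=\prod_i\ell_i^{\,i-r}$. Summing geometric series gives, for $0\leq\kappa\leq1$,
\begin{equation}\label{eq:shells}
\sum_\ell W(\ell)=O(T^N),\qquad\sum_{2\ell_{r-1}\geq T^{\kappa-1}}W(\ell)=O(T^{N-\kappa}).
\end{equation}

\begin{Lemma}\label{lm:box}
The following statements hold, locally uniformly in $R>2|u|^{-2}$.
\begin{itemize}
\item[(i)] There is an affine map $Y\mapsto X_0(Y)\in U^\perp$ such that $\Hb_\chi$ consists of the matrices $X_0(Y)+B+\imath Y$ with $B\in U$, $Y>0$ and $\bar u^tYu=1$. In these coordinates $d\vol=c\,dB\,d\rho$.
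\item[(ii)] We have $\rho(\cY)=(p(R)+O(T^{-1/4}))\,T^N$, where $p$ is positive and $\frac12$-H\"older.
\item[(iii)] Let $0<\kappa<1/10$ and let $T$ be large. Outside a set of $\rho$-measure $O(T^{N-\kappa})$, each $Y\in\cY$ has the form $s^{-1}\gamma Y'\gamma^t$ with $\gamma\in\GL(r,\Z)$, $s\geq T^{1/2}$ and $\|Y'^{\pm1}\|\leq CT^{3r\kappa}$.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) The equation $Zu=w$ reads $Xu=w-\imath Yu$. By a dimension count, the image of $X\mapsto Xu$ is the whole real hyperplane $\Im(\bar u^tv)=0$. So the equation can be solved exactly when $\bar u^tYu=1$.

The tangent space of $\Hb_\chi$ is the symmetric square of $u^\perp=\{\xi\in\C^r:\ \xi^tu=0\}$. Its metric is the symmetric square of the Hermitian form $Y^{-1}$ restricted to $u^\perp$. That form has determinant $c\,\bar u^tYu/\det Y$, and taking the symmetric square raises the determinant to the power $r$.

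(ii) Write $Y=O\,\diag(\lambda)\,O^t$ with $O$ orthogonal, with columns $o_i$. The Lebesgue measure on $\Sym_r(\R)$ is $c\prod_{i<j}(\lambda_j-\lambda_i)\,d\lambda\,dO$. Thickening a shell by the dilations with factor in $[1,2]$, we see that its $\rho$-measure is $O(W(\ell))$. By \eqref{eq:shells}, we may therefore restrict to $\lambda_{r-1}\leq T^{-1/2}$.

On this region the equation $\bar u^tYu=1$ determines $\lambda_r$, and $\lambda_r|o_r^tu|^2=1+O(T^{-1/2})$. Eliminating $\lambda_r$ gives
\begin{equation}\label{eq:density}
d\rho=c\,\big(1+O(T^{-1/2})\big)\prod_{i<j<r}(\lambda_j-\lambda_i)\prod_{i<r}\lambda_i^{-r}\;d\lambda_1\cdots d\lambda_{r-1}\,dO.
\end{equation}
By homogeneity, the integral over $T^{-1}\leq\lambda_1\leq\dots\leq\lambda_{r-1}\leq T^{-1/2}$ equals $cT^N(1+O(T^{-1/2}))$. The condition $\lambda_r\leq R$ becomes $|o_r^tu|^2\geq R^{-1}+O(T^{-1/2})$. So (ii) holds with $p(R)$ proportional to the measure of $\{\xi\in S^{r-1}:\ |\xi^tu|^2\geq R^{-1}\}$. This function is positive for $R>2|u|^{-2}$, and $\frac12$-H\"older by \eqref{eq:sublevel}.

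(iii) By \eqref{eq:shells} we may assume $\lambda_{r-1}\leq T^{\kappa-1}$. Then $s:=(\det Y)^{-1/r}\geq cT^{(1-\kappa)(r-1)/r}\geq T^{1/2}$. Suppose that a non-zero $v\in\Z^r$ satisfies $v^tYv\leq T^{-2\kappa-(r-1)/r}$. Then
$$
|v|\leq T^{-\kappa+1/(2r)}\qquad\text{and}\qquad|v^to_r|\leq CT^{-\kappa-(r-1)/(2r)}.
$$
For a given $v$, the second condition holds on a set of $O$ of measure $O(T^{-\kappa-(r-1)/(2r)}/|v|)$. The sum over $v$ is $O(T^{-r\kappa})$, so by \eqref{eq:density} we may discard these $Y$. For the others, $sY$ has determinant one and minimum at least $cT^{-3\kappa}$ on $\Z^r\setminus\{0\}$. We take for $Y'$ its Minkowski reduction.
\end{proof}

\section{Tameness of the counting function}\label{sec:tame}
\subsection{Reduction theory and definable sets}
Let $\fF\subset\Hb_r$ be Siegel's fundamental domain for $\Gamma_0$. It is semialgebraic and meets only finitely many of its translates. For $X+\imath Y\in\fF$ and $y_i:=Y_{ii}$, we have (see \cite[Ch.~I]{Kli})
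\begin{equation}\label{eq:siegel}
|X_{ij}|\leq\tfrac12,\qquad\tfrac{\sqrt3}{2}\leq y_1\leq\dots\leq y_r,\qquad|Y_{ij}|\leq\tfrac12y_i\ \ (i<j),\qquad Y\asymp\diag(y).
\end{equation}
Let $\dep(Z)$ be the inverse of the least squared Hodge norm of a non-zero vector of $\Z^{2r}$. This {\em depth} is $\Gamma_0$-invariant, changes by a bounded factor over bounded distances, and is comparable to $y_r$ on $\fF$.

Let $\fF'$ be the union of the translates of $\fF$ by a set of representatives of $\Gamma\backslash\Gamma_0$. Choose a semialgebraic set $\fD\subset\fF'$ meeting every $\Gamma$-orbit exactly once. For $t\geq2$, let $\cE(t)$ be the part of $\cE$ where $\|X\|\leq t$ and $t^{-1}I\leq Y\leq tI$. Its points are at distance $O(\log t)$ from $o$.

We refer to \cite{vdDM} for o-minimality. In particular, the members of a definable family have a bounded number of connected components. The next lemma is well known (compare \cite{YC}).

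\begin{Lemma}\label{lm:cover}
Let $A$ vary in a definable family of subsets of $\R^l$ of dimension at most $j$. For $\beta\leq1\leq t$, the set $A\cap[-t,t]^l$ is covered by $O((t/\beta)^j)$ cubes of side $\beta$.
\end{Lemma}
\begin{proof}
We may assume that $A$ is closed. Take a grid of mesh $\beta$ in general position, so that $A$ misses its faces of dimension less than $l-j$. If a cube meets $A$, consider a face of least dimension that meets $A$. Its relative interior contains a whole connected component of the intersection of $A$ with its affine span. There are $O((t/\beta)^j)$ relevant affine spans, and each contributes a bounded number of components.
\end{proof}

\subsection{Periods over a fundamental domain}
Let $k=\dim(V\cap\ker\pp)$. Let $\cP$ be the set of $x\in\widetilde\cM$ of area one with $Z(x)\in\fF'$.

\begin{Proposition}\label{prop:pieces}
The set $\cP$ is a finite disjoint union of pieces $P$, each equipped with relative periods $z:P\to\C^k$, such that:
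\begin{itemize}
\item[(i)] the map $(\chi,z)$ is injective on $P$ with definable image, and both $Z(x)$ and the image of $x$ in $\Omega\cM$ are definable functions of $(\chi,z)$;
\item[(ii)] on $P$, the measure $\nu$ is a constant multiple of the Lebesgue measure in $z$, and $|z(x)|\leq C\,\dep(Z(x))$;
\item[(iii)] $\nu(P\cap\cF_{\chi'})\leq C$ for all $\chi'\in\cD$.
\end{itemize}
\end{Proposition}
\begin{proof}
Cover $\overline{\mathfrak M}_{g,n}$ by finitely many polydiscs, each relatively compact in a plumbing chart. Let $t_e$ be the plumbing parameters in such a chart. Cover the locus of smooth curves by finitely many simply connected open sectors, on each of which $\tau_e=\frac{1}{2\pi\imath}\log t_e$ has a branch with $|\Re\,\tau_e|\leq1$. On a sector, the integral of $\omega$ over a flat family of relative cycles has the classical form (see \cite[Ch.~III]{Fay})
\begin{equation}\label{eq:plumbing}
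f+\sum_en_e\,\varrho_e\tau_e,\qquad n_e\in\Z.
\end{equation}
Here $\varrho_e$ is the period of $\omega$ on the $e$-th vanishing cycle. The functions $f$ and $\varrho_e$ are holomorphic on the extended Hodge bundle and linear in $\omega$. So all periods are definable over a sector. The differentials of area one form a bounded subset of the extended Hodge bundle, and hence $f$ is bounded on them.

The preimage of a sector in $\Gamma\backslash\widetilde\cM$ has finitely many components. On each of them $V$ is constant in a flat trivialization. Choosing a marking gives a section of $\widetilde\cM$ over the component, along which $\chi$ and $Z$ are definable. Let $z$ consist of $k$ relative periods that restrict to coordinates on $V\cap\ker\pp$.

Only finitely many $\Gamma$-translates of such a section meet $\cP$. Indeed, the period map to $\Gamma\backslash\Hb_r$ is definable, for the definable structure given by $\fF'$, by \cite[Th.~1.3]{BKT}. So the set of pairs $(x,Z')$ with $x$ in the section and $Z'\in\fF'\cap\Gamma Z(x)$ is definable. It is the disjoint union of the open and closed subsets $\{Z'=\gamma Z(x)\}$, $\gamma\in\Gamma$, and thus only finitely many of these are non-empty. On each translate, $(\chi,z)$ is definable and locally injective. A finite subdivision now gives (i) and the first half of (ii).

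The $e$-th plumbing annulus has modulus $\Im\,\tau_e$. By the length-area inequality, every holomorphic form $\alpha$ satisfies
\begin{equation}\label{eq:lengtharea}
|\varrho_e(\alpha)|^2\,\Im\,\tau_e\leq\mathrm{Area}(\alpha).
\end{equation}
If $\varrho_e(\omega)\neq0$, the vanishing cycle defines a non-zero element of the dual lattice of $\Lambda$. By \eqref{eq:lengtharea}, its squared Hodge norm is $O(1/\Im\,\tau_e)$. This lattice is commensurable with $\Z^{2r}$, so $\Im\,\tau_e\leq C\,\dep(Z)$. Together with \eqref{eq:plumbing}, this proves (ii).

On $P\cap\cF_{\chi'}$ the absolute periods $\varrho_e$ are constant. By \eqref{eq:lengtharea}, the holomorphic function $\varrho_e\tau_e$ takes its values there in a rectangle of area at most $2$. Hence $z_1,\dots,z_k$ are fixed linear combinations of finitely many definable holomorphic functions $\xi_j$, each with values in a set of bounded area. Expanding $dz_1\wedge\dots\wedge dz_k$, we obtain
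$$
\nu(P\cap\cF_{\chi'})\leq C\sum_{j_1<\dots<j_k}\int_{P\cap\cF_{\chi'}}|d\xi_{j_1}\wedge\dots\wedge d\xi_{j_k}|^2.
$$
By o-minimality, the number of isolated points in a fiber of $(\xi_{j_1},\dots,\xi_{j_k})$ is bounded independently of $\chi'$. The change of variables formula then bounds each integral, which proves (iii). When $k=0$, (iii) follows from (i).
\end{proof}

\begin{Corollary}\label{cor:tame}
There is a definable family $\{A_\theta\}$ of subsets of $\cE$ with the following property. For all $t\geq2$, $\eps\leq1$ and $E$ in the given family, there is a positive measure $\varpi$ of mass at most $t^C$ such that
$$
F=v_\eps^{-1}\int\mathbf 1_{A_\theta}\,d\varpi(\theta)\qquad\text{on }\cE(t).
$$
\end{Corollary}
\begin{proof}
Let $\theta=(P,\gamma,z,\eps,E)$, with $\gamma\in G$. Define $A_\theta$ as the set of $(Z,\chi')$ for which some $x\in P\cap\widetilde E$ has coordinates $(\gamma\chi',z)$ and satisfies $Z(x)\in\fD$ and $d(Z(x),\gamma Z)\leq\eps$. Then $v_\eps F$ is obtained from $\mathbf 1_{A_\theta}$ by summing over $P$ and $\gamma\in\Gamma$ and integrating over $z$.

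Suppose that $A_\theta$ meets $\cE(t)$, with $\gamma\in\Gamma$. Then $\dep(Z(x))\leq t^C$, so $|z|\leq t^C$. By \eqref{eq:siegel}, both $Z$ and $\gamma Z$ are at distance $O(\log t)$ from $\imath I$. Thus $\|\gamma\|\leq t^C$, which leaves at most $t^C$ values of $\gamma$.
\end{proof}

\begin{Lemma}\label{lm:smooth}
Let $A\subset\cE(t)$ vary in a definable family, and let $\phi=\sum_{\gamma\in\Gamma}\mathbf 1_A\circ\gamma$, regarded as a function on $\Gamma\backslash G$. Fix $l\geq1$. For $0<\beta<1$, there are $\phi^\pm\in C_c^\infty(\Gamma\backslash G)$ such that
$$
\phi^-\leq\phi\leq\phi^+,\qquad\langle\phi^+-\phi^-\rangle\leq t^C\beta,\qquad\|\phi^\pm\|_{C^l}\leq(t/\beta)^C.
$$
Here the $C^l$-norm is defined by left invariant vector fields.
\end{Lemma}
\begin{proof}
View $\cE$ as the hypersurface $\{(X,Y,a):\ \bar a^tYa=1\}$ in a Euclidean space. At bounded distance from $\cE(t)$, the Euclidean and invariant metrics agree up to a factor $t^C$. The boundary of $A$ in $\cE$ has smaller dimension than $\cE$. By Lemma~\ref{lm:cover}, its $2\beta$-neighborhood has measure at most $t^C\beta$. Lift the $\beta$-neighborhood and the $\beta$-interior of $A$ to $G$. Convolve their indicator functions with a bump function of width $c\beta$, and sum over $\Gamma$. At most $t^C$ terms of the sum are non-zero at any point.
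\end{proof}

\section{The contribution of the cusps}\label{sec:cusp}
\subsection{A quadric attached to a cusp}
For $1\leq j\leq r$, let $q_j$ be the quadratic form $\sum_{i\geq j}a_ib_i$ on $\R^{2r}$. Its Hermitian extension to $\C^{2r}$ is
$$
Q_j(b,a)=\Re\sum_{i\geq j}\bar a_ib_i.
$$
Both are invariant under the diagonal matrices of $G$.

\begin{Lemma}\label{lm:quadric}
If $(Z,(b,a))\in\cE$ and $Z\in\fF$, then $|Q_j(b,a)|\leq Cy_r^{-1/(2r)}$ for some $j$.
\end{Lemma}
\begin{proof}
Put $y_0=1$, and choose $j$ with $y_j/y_{j-1}\geq y_r^{1/r}$. Since $\bar a^tYa=1$, we have $|a_i|\leq Cy_i^{-1/2}$. Now $Q_j=\Re\sum_{i\geq j}\sum_l\bar a_iZ_{il}a_l$. The sum $\sum_{i,l\geq j}\bar a_i\,\imath Y_{il}\,a_l$ is purely imaginary, so the terms with $l\geq j$ contribute $O(y_j^{-1})$. By \eqref{eq:siegel}, each term with $l<j$ is $O((y_l/y_i)^{1/2})=O((y_{j-1}/y_j)^{1/2})$.
\end{proof}

For large $t$, split $F=F_t+F^t$. Here $F_t$ is the restriction of $F$ to the $\Gamma$-orbits of the points of $\cE(t)$ with $Z\in\fD$. By \eqref{eq:siegel}, the depth is at least $ct^\delta$ wherever $F^t\neq0$. For a large constant $C_0$, put
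$$
\cQ_j(\eta):=\{(Z,\chi')\in\cE:\ d(Z,\imath I)\leq C_0,\ |Q_j(\chi')|\leq\eta\}.
$$
Fix $\gamma\in\Gamma_0$. By Proposition~\ref{prop:pieces} (iii), the points $x\in\cF_{\chi'}$ with $\gamma Z(x)\in\fF$ have bounded $\nu$-measure. Also, a point of $\fF$ is at bounded distance from $\imath\,\diag(y)$. Hence Lemma~\ref{lm:quadric} gives
\begin{equation}\label{eq:majorant}
F^t(Z,\chi')\leq Cv_\eps^{-1}\sum_y\sum_{j=1}^r\sum_{\gamma\in\Gamma_0}\mathbf 1_{\cQ_j(\eta_y)}\big(g_y\gamma\cdot(Z,\chi')\big).
\end{equation}
In this sum $y$ runs over the tuples of powers of two with $\frac12\leq y_1\leq\dots\leq y_r$ and $y_r\geq ct^\delta$. The element $g_y\in G$ is diagonal and sends $\imath\,\diag(y)$ to $\imath I$, and $\eta_y=Cy_r^{-1/(2r)}$. Only the tuples with $y_r\asymp\dep(Z)$ contribute.

The function $Q_j$ is analytic and not identically zero on the connected manifold $\cE$. So $\mm(\cQ_j(\eta))=O(\eta^\delta)$, and integrating \eqref{eq:majorant} yields
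\begin{equation}\label{eq:meantail}
\langle F^t\rangle=O(v_\eps^{-1}t^{-\delta}).
\end{equation}

\subsection{Averages over closed horospheres}
We need the analogue of \eqref{eq:meantail} on the locus where the $a$-periods equal $u$, which has measure zero in $\cE$. Let $\Tb=\Sym_r(\R)/L\,\Sym_r(\Z)$, with its probability measure $dX$. For $X\in\Sym_r(\R)$ and $Y\in\cY$, set
$$
\mathbf e(X,Y):=\big(X+\imath Y,\ ((X+\imath Y)u,\,u)\big)\in\cE.
$$
The image of this point in $\Gamma\backslash\cE$ depends only on $Y$ and on the class of $X$ in $\Tb$.

\begin{Proposition}\label{prop:cusp}
Uniformly in $g_1\in G$, $j$, and $\eta\leq1$, we have
$$
\int_\cY\int_\Tb\sum_{\gamma\in\Gamma_0}\mathbf 1_{\cQ_j(\eta)}\big(g_1\gamma\cdot\mathbf e(X,Y)\big)\,dX\,d\rho=O\big((\eta^{1/4}+T^{-1/16})\,T^N\big).
$$
\end{Proposition}
\begin{proof}
We let $X$ range over a bounded fundamental domain of $\Tb$. Write $Y=O\lambda O^t$ with $\lambda=\diag(\lambda_i)$, and put
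$$
m_Y=\diag(O\lambda^{1/2},O\lambda^{-1/2})\in G,\qquad a=\lambda^{1/2}O^tu.
$$
Then $|a|=1$ and $\mathbf e(X,Y)=\nn(X)m_Y\cdot(\imath I,(\imath a,a))$. Since $m_Y$ normalizes the group $\nn(\Sym_r(\R))$, the inner integral is unchanged if we replace $m_Y$ by $m_Y\nn(B)$. We average over $B$ in the unit ball. The term of index $\gamma$ becomes
$$
\psi_\gamma(X,Y):=\mathrm{Prob}_B\big\{h\,\nn(B)\cdot(\imath I,(\imath a,a))\in\cQ_j(\eta)\big\},\qquad h:=g_1\gamma\,\nn(X)\,m_Y.
$$
It vanishes unless $h$ lies in a fixed compact set. Below, $\Omega$ denotes a sufficiently large compact subset of $G$.

\medskip
\noindent\underline{Step 1: a bound for each shell.}
Let $Y$ vary in the shell $\ell$, and put $D=\diag(\ell^{-1/2},\ell^{1/2})\in G$. If $\psi_\gamma\neq0$ somewhere on this shell, then $g_1\gamma\in\Omega D\Omega$. Fix a small neighborhood $\Omega_0$ of the identity such that the sets $\gamma\Omega_0$, $\gamma\in\Gamma_0$, are disjoint. Then the sets $g_1\gamma\Omega_0$ are disjoint too. They lie in the set $G_\ell$ of matrices whose singular values agree with those of $D$ up to a fixed factor. By the formula for the Haar measure in Cartan coordinates, $G_\ell$ has measure $O(\prod_i\ell_i^{\,i-r-1})$. This bounds the number of relevant $\gamma$.

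For each $\gamma$, the condition $h\in\Omega$ confines $X+\imath Y$ to a ball of bounded radius in $\Hb_r$. Thicken $\cY$ by dilations with factor in $[1,2]$, and compare with the invariant measure $(\det Y)^{-r-1}dX\,dY$ of $\Hb_r$. We find that the support of $\psi_\gamma$ in the shell has $dX\,d\rho$-measure $O(\prod_i\ell_i)$.

So the shell contributes $O(W(\ell))$. By \eqref{eq:shells}, it is enough to gain a factor $\eta^{1/4}+T^{-1/16}$ on the shells with $\ell_{r-1}\leq T^{-1/2}$, for $T$ large. Consider such a shell.

\medskip
\noindent\underline{Step 2: the exceptional $\gamma$.}
Every $g\in G_\ell$ has $r-1$ singular values of size at least $cT^{1/4}$, and the others are bounded. Let $\Pi(g)\subset\R^{2r}$ be the span of its first $r-1$ left singular vectors. Each unit vector of $\Pi(g)$ is the image under $g$ of a vector of norm $O(T^{-1/4})$. Moreover, $g$ differs by a bounded matrix from a matrix with image $\Pi(g)$. It follows that $\Pi(gg')$ is within $O(T^{-1/4})$ of $\Pi(g)$ for $g'\in\Omega_0$.

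Put $\vartheta=\eta^{1/2}+T^{-1/8}$. Call $\gamma$ {\em exceptional} if $|q_j|\leq\vartheta$ on all unit vectors of $\Pi(g_1\gamma)$. If $\gamma$ is exceptional, the first left singular vector $v$ of any $g\in g_1\gamma\Omega_0$ satisfies $|q_j(v)|\leq C\vartheta$. The set $G_\ell$ is left invariant under $\mathrm U(r)$, which is transitive on the unit sphere of $\R^{2r}$. By \eqref{eq:sublevel}, these $g$ form a proportion $O(\vartheta^{1/2})$ of $G_\ell$. Repeating Step 1, we see that the exceptional $\gamma$ contribute $O(\vartheta^{1/2}W(\ell))$.

\medskip
\noindent\underline{Step 3: the other $\gamma$.}
Let $\gamma$ be non-exceptional, and suppose $h\in\Omega$. The matrix $g_1\gamma=h\,m_Y^{-1}\nn(-X)$ differs by a bounded matrix from one with image in $h(\R^r\times0)$. So every unit vector of $\Pi(g_1\gamma)$ is within $O(T^{-1/4})$ of $h(\R^r\times0)$. Hence the quadratic form $q(v):=q_j(h(v,0))$ on $\R^r$ has norm at least $c\vartheta$.

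The function $B\mapsto Q_j\big(h(\imath a+Ba,a)\big)$ is a polynomial of degree at most two. Its quadratic part is $q(B\,\Re\,a)+q(B\,\Im\,a)$. At $B=vv^t$ this equals $|v^ta|^2q(v)$, so it is non-zero whenever $q\neq0$ and $a\neq0$. By compactness of the unit spheres in $q$ and $a$, its norm is at least $c\|q\|\geq c\vartheta$. Now \eqref{eq:sublevel} gives $\psi_\gamma\leq C(\eta/\vartheta)^{1/2}\leq C\eta^{1/4}$. So these $\gamma$ contribute $O(\eta^{1/4}W(\ell))$, and the proposition follows.
\end{proof}

For $Y\in\cY$ we have $\dep(X+\imath Y)\leq CT$. So only $O(\log^rT)$ tuples $y$ occur in \eqref{eq:majorant} at the points $\mathbf e(X,Y)$. For large $t\leq T$, Proposition~\ref{prop:cusp} and Lemma~\ref{lm:box} (ii) therefore give
\begin{equation}\label{eq:tail}
\frac1{\rho(\cY)}\int_\cY\int_\Tb F^t(\mathbf e(X,Y))\,dX\,d\rho=O\big(v_\eps^{-1}t^{-\delta}\log^rT\big).
\end{equation}

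\section{Proof of Theorem~\ref{th:linear} a)}
We use the effective equidistribution of expanding closed horospheres \cite[Prop.~2.4.8]{KM}, in the following form. Let $d_s=\diag(s^{-1/2}I,s^{1/2}I)$. There are $l$ and $\delta_0>0$ such that, for $s\geq1$ and $\phi\in C_c^\infty(\Gamma\backslash G)$,
\begin{equation}\label{eq:horo}
\int_\Tb\phi(\Gamma\nn(X)d_s)\,dX=\langle\phi\rangle+O(s^{-\delta_0}\|\phi\|_{C^l}).
\end{equation}

\begin{proof}
We take $t=T^{\kappa_1}$ and $\eps=T^{-\kappa_2}$. The exponents $\kappa>\kappa_1>\kappa_2>0$ will be chosen small, in this order.

\medskip
\noindent\underline{Step 1: equidistribution in the torus.}
Let $A\subset\Tb$ vary in a definable family. We claim that the average of $\mathbf 1_A$ over a ball of radius $S$ in any translate of $U$ is
\begin{equation}\label{eq:weyl}
\int_\Tb\mathbf 1_A\,dX+O(S^{-\delta}).
\end{equation}
By Lemma~\ref{lm:cover}, $\mathbf 1_A$ lies between two smooth functions whose integrals differ by $O(\beta)$ and whose derivatives of order $i$ are $O(\beta^{-i})$. A non-trivial character of $\Tb$ has the form $X\mapsto\exp(2\pi\imath\,\mathrm{tr}(qX)/L)$, where $q$ is the matrix of a non-zero integral quadratic form. The matrices $\xi\xi^t$ with $\xi\in D_u$ lie in $U$. So by \eqref{eq:dioph}, the frequency of this character along $U$ has norm at least $c\|q\|^{-A_0}$. Its average over the ball is therefore $O(\|q\|^{A_0}/S)$. Summing the Fourier series gives an error $O(\beta+\beta^{-C}/S)$, which proves \eqref{eq:weyl}.

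Fix $Y\in\cY$. By Lemma~\ref{lm:box} (i), the points of $\cB_{S,T}$ with imaginary part $Y$ form a ball of radius $S+O(1)$ in $X_0(Y)+U$. Apply Corollary~\ref{cor:tame} on $\cE(T)$, and then \eqref{eq:weyl} to the slices of the sets $A_\theta$. Integrating over $Y$, we get
\begin{equation}\label{eq:step1}
\frac1{\vol(\cB_{S,T})}\int_{\cB_{S,T}}F\,d\vol=\frac1{\rho(\cY)}\int_\cY\int_\Tb F(\mathbf e(X,Y))\,dX\,d\rho+O(T^CS^{-\delta}).
\end{equation}
We choose the exponent $A$ in the theorem so that the last term is $O(T^{-1})$ for $S\geq T^A$.

\medskip
\noindent\underline{Step 2: equidistribution of the tori.}
Let $Y=s^{-1}\gamma Y'\gamma^t$ be as in Lemma~\ref{lm:box} (iii), and put $\hat\gamma=\diag(\gamma,\gamma^{-t})\in\Gamma_0$. Then
$$
\mathbf e(X,Y)=\hat\gamma\;\nn(\gamma^{-1}X\gamma^{-t})\,d_s\,g\cdot o,
$$
where $g\in G$ does not depend on $X$, and $\|g\|\leq CT^{3r\kappa}$. The map $X\mapsto\gamma^{-1}X\gamma^{-t}$ is an automorphism of $\Tb$. As $\Gamma$ is normal in $\Gamma_0$, left multiplication by $\hat\gamma$ acts on $\Gamma\backslash G$, preserving mean values and $C^l$-norms. Right multiplication by $g$ changes $C^l$-norms by a factor $O(T^{C\kappa})$.

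Let $\phi$ be as in Lemma~\ref{lm:smooth}. Take $\beta=T^{-\kappa}$ and apply \eqref{eq:horo} to the translates of $\phi^\pm$. Since $t\leq T^\kappa$ and $s\geq T^{1/2}$, we obtain
$$
\int_\Tb\phi(\mathbf e(X,Y))\,dX=\langle\phi\rangle+O\big(t^CT^{-\kappa}+T^{C\kappa-\delta_0/2}\big).
$$
The exponents $C$ do not depend on $\kappa$. We fix $\kappa$ so small that the second error term is at most $T^{-\kappa}$.

By Corollary~\ref{cor:tame}, $v_\eps F_t$ is an integral of such functions $\phi$ against a measure of mass at most $t^C$. Also $v_\eps F_t\leq t^C$ everywhere, which takes care of the $Y$ excluded in Lemma~\ref{lm:box} (iii). Hence
\begin{equation}\label{eq:step2}
\frac1{\rho(\cY)}\int_\cY\int_\Tb F_t(\mathbf e(X,Y))\,dX\,d\rho=\langle F_t\rangle+O(v_\eps^{-1}t^CT^{-\kappa}).
\end{equation}
Choose $\kappa_1$ so that $t^C\leq T^{\kappa/2}$. Then choose $\kappa_2$ so small that the error terms in \eqref{eq:meantail}, \eqref{eq:tail} and \eqref{eq:step2} are bounded by negative powers of $T$. Combining these three estimates with \eqref{eq:step1} gives
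\begin{equation}\label{eq:average}
\int_{\cB_{S,T}}F\,d\vol=\big(\langle F\rangle+O(T^{-\delta})\big)\vol(\cB_{S,T}).
\end{equation}

\medskip
\noindent\underline{Step 3: back to the count.}
Suppose $d(Z,Z')\leq\eps$. Then $e^{-\eps}Y\leq Y'\leq e^\eps Y$, and $\|X-X'\|=O(\eps)$ when $Y$ is bounded. So in \eqref{eq:sandwich} we can take for $\cB^\pm$ the boxes with parameters $(S\pm1,\,e^{\pm\eps}T,\,e^{\pm\eps}R)$. The proof of \eqref{eq:average} applies to these boxes with the same function $F$. By Lemma~\ref{lm:box} (i) and (ii), we have $\vol(\cB_{S,T})\sim cS^{\dim U}T^N$ and
$$
\vol(\cB^\pm)=\big(1+O(S^{-1}+\eps^{1/2}+T^{-1/4})\big)\vol(\cB_{S,T}).
$$
The result now follows from \eqref{eq:sandwich} and \eqref{eq:mean}.
\end{proof}

\section{Proofs of the remaining statements}
\subsection{Proof of Corollary~\ref{cor:haupt}}
\begin{proof}
Cover $K$ by finitely many relatively compact period charts. The balls in these charts, intersected with the locus of area one, form a definable family. A ball $E$ of radius $\eps$ centered in $K$ satisfies $\mu(E)\geq c\eps^{2\dim_\C\cH}$. Take for $T$ a large enough power of $1/\eps$, and $S=T^A$. Then the right hand side of \eqref{eq:main} is positive. So $\cF_\chi$ has a point over $E$ with period matrix in $\cB_{S,T}$.
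\end{proof}

\subsection{Proof of Theorem~\ref{th:linear} b)}
\begin{proof}
Since $r\geq3$ and the periods generate a dense subgroup of $\C$, the orbit $\Gamma_0\chi$ is dense in $\cD$ (see \cite{Kap,CDF}). Then the closure of $\Gamma\chi$ has non-empty interior. It is all of $\cD$, because $\Gamma$ acts ergodically on $\cD$ by Moore's theorem.

Let $Z_0$ be the center of the balls, and write $(Z_0,\chi)=g_0\cdot o$. The orbit $\Gamma g_0H$ is dense in $\Gamma\backslash G$, and $H$ is simple and non-compact. In this situation, a theorem of Shah \cite{Shah} states that for all $\phi\in C_c(\Gamma\backslash G)$,
$$
\int_{\mathrm U(r-1)}\phi(\Gamma g_0kh)\,dk\longrightarrow\langle\phi\rangle\qquad\text{as }h\to\infty\text{ in }H.
$$
Since $E$ is relatively compact, $F$ has compact support in $\Gamma\backslash G$. By Corollary~\ref{cor:tame} and Lemma~\ref{lm:smooth}, the convergence also holds for $\phi=F$. So the average of $F$ over $\cB_t$ tends to $\langle F\rangle$.

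Finally, the volume of a ball in a symmetric space of non-compact type is asymptotic to $c\,t^\alpha e^{\alpha't}$ for some constants $\alpha,\alpha'$. Apply \eqref{eq:sandwich} with $\cB^\pm=\cB_{t\pm\eps}$, let $t\to\infty$, and then let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:linear} c)}
\begin{proof}
Give $\Omega\cM$ the volume form defined by the Hermitian area form. By \cite[Th.~1.3]{Ng}, the set of differentials of area less than one in $\Omega\cM$ has volume
$$
\frac{\pi^{2r}}{(2r)!}\,J,\qquad\text{where }J:=\big|c_1^{2r-1}(\mathcal O(-1))\cdot[\overline\cM]\big|.
$$
On $\C^{2r}$ the area form has eigenvalues $\pm\frac12$. So this volume form is $4^{-r}\,\mathrm{Leb}$ in absolute value, and
$$
\mu(E)=4r\,\frac{(2\pi)^{2r}}{(2r)!}\,J.
$$
The formula follows from $|\zeta(1-2r)|=2\,(2r-1)!\,(2\pi)^{-2r}\zeta(2r)$.
\end{proof}

\end{document}
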